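\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cl}{Claim}
\newtheorem{fact}{Fact}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\bias}{\mathsf{bias}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{When No Solver Can Help:\\ PSPACE-Hardness of Approximation for Stochastic Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each edge of a weighted graph exists independently with a known probability. A policy probes edges in an order of its choice, must match every probed edge that exists, and may probe each vertex only a limited number of times. Linear programming gives a constant fraction of the value of the best adaptive policy. How hard is it to get close to that value? We prove the following.
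\begin{itemize}
\item Approximating weighted stochastic matching within some constant factor is PSPACE-complete, even on bipartite graphs. Unless PSPACE equals the polynomial hierarchy, near-optimal policies have no polynomial-size description, even one that may call an integer programming solver. This answers the complexity question of [Bansal et al.\ 2010] for the weighted problem.
\item The proof rests on a new PCP theorem for games against nature, in which the player chooses the order of the rounds.
\item In contrast, when the edge probabilities are bounded below, any fixed accuracy can be reached in alternating polynomial time with only $O(\log n)$ alternations. The same method places the approximation of bounded-occurrence stochastic satisfiability in the polynomial hierarchy.
\end{itemize}
\end{abstract}

\section{Introduction}

The stochastic matching problem of Chen et al.~\cite{CIKMR} models a kidney exchange or a dating service that can learn whether a match works only by attempting it. Each edge $e$ of a graph has a weight $w_e$ and exists independently with probability $p_e$. We probe edges one at a time, and a probed edge that exists joins the matching for good. Each vertex $v$ has a timeout $t_v$, which bounds the number of probes at $v$. The benchmark $\opt$ is the expected weight obtained by the best adaptive policy.

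Bansal et al.~\cite{BGLMNR} gave the first constant-factor approximation for the weighted problem by rounding a linear program, and their constants have been improved many times. They closed by asking whether the problem is NP-complete. Behind this lies a basic question about adaptivity. An optimal policy is a decision tree of exponential size. If we give up a small fraction of its value, is there a short policy that a good enough solver could find? We show that, under standard assumptions, there is not.

\begin{thm}\label{th:main}
There is a constant $\eps>0$ such that, given a weighted stochastic matching instance and a number $Z$, it is PSPACE-complete to distinguish $\opt\ge Z$ from $\opt\le(1-\eps)Z$. This holds on bipartite graphs in which every timeout is $1$ or unlimited, and all weights and inverse probabilities are polynomially bounded.
\end{thm}

NP-hardness would only say that a good policy is hard to find. Theorem~\ref{th:main} also says that it cannot be written down. We describe a policy by a randomized circuit that maps the outcomes so far to the next probe.

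\begin{thm}\label{th:policy}
Let $\eps$ be as in Theorem~\ref{th:main}. If every instance has a polynomial-size circuit whose policy earns $(1-\eps/2)\opt$, then PSPACE $=$ MA. If such circuits exist when oracle gates for a fixed language in the polynomial hierarchy PH are allowed, then PSPACE $=$ PH.
\end{thm}

Both theorems extend to the problems that contain stochastic matching. These include the matching-probing model and stochastic $4$-set packing of~\cite{BGLMNR}, and stochastic probing over intersections of matroids~\cite{GN}.

The obstacle to Theorem~\ref{th:main} is that the policy chooses the order of its probes. Proofs of PSPACE-hardness of approximation for games against nature rely on a fixed order of turns~\cite{CFLS}. A gadget in a graph can punish a move made out of turn, but only at the scale of that gadget. A policy willing to lose an $\eps$ fraction can therefore cut a chain of turns every $1/\eps$ steps and play the pieces in reverse. Our main idea is to start from a game that needs no global order.

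\paragraph{A PCP Theorem with Free Order.}
A \emph{box formula} is a 3-CNF formula $\varphi$ whose variables are partitioned into boxes. Each box holds one \emph{coin} and any number of \emph{choice variables}. In each step a player picks an unopened box and assigns its choice variables. Its coin is then set uniformly at random and shown to her. Play ends when all boxes are open. Let $\val(\varphi)$ be the largest expected fraction of satisfied clauses that she can achieve.

\begin{thm}\label{th:pcp}
There is a constant $\eps_0>0$ such that it is PSPACE-hard to distinguish box formulas with $\val(\varphi)=1$ from those with $\val(\varphi)\le1-\eps_0$. In the first case, value $1$ is achieved by opening the boxes in a fixed order that the reduction outputs.
\end{thm}

The proof (\S\ref{sec:pcp}) runs an interactive proof for PSPACE along all paths of a directed acyclic graph at once. The graph keeps a long path after a constant fraction of its edges is deleted, and one such path is enough to expose a false statement. The only timing rule is that a box is filled before its own coin is seen. This rule is local, and timeouts can enforce it (\S\ref{sec:match}).

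\paragraph{Large Probabilities.}
The hard instances have edge probabilities that are inverse polynomial in the number $n$ of vertices. This appears to be necessary. Recall that PSPACE is alternating polynomial time, and that PH is the part with $O(1)$ alternations.

\begin{thm}\label{th:upper}
For every $\eps>0$ there is a constant $c$ with the following property. On stochastic matching instances in which every $p_e\ge p$, an alternating machine distinguishes $\opt\ge Z$ from $\opt\le(1-\eps)Z$ with $O(p^{-c}\log n)$ alternations, in time polynomial in the input size and $1/p$. The graph, weights and timeouts are arbitrary.
\end{thm}

Thus Theorem~\ref{th:main} cannot hold with probabilities $n^{-o(1)}$ unless all of PSPACE can be decided in polynomial time with $n^{o(1)}$ alternations. The proof (\S\ref{sec:upper}) uses a pruning procedure whose number of alternations does not grow with the length of the game.

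\paragraph{Bounded Occurrences.}
In Max-SSAT, the variables $x_1,r_1,x_2,r_2,\dots$ of a 3-CNF formula are set in this fixed order, the $x_i$ by the player and the coins $r_i$ by nature. The goal is to maximize the expected number of satisfied clauses. Pruning gives the following.

\begin{thm}\label{th:ssat}
Fix $k$ and $\eps>0$. For Max-SSAT instances with $m$ clauses in which each coin occurs at most $k$ times, distinguishing optimum at least $Z+\eps m$ from optimum at most $Z-\eps m$ is in PH.
\end{thm}

So the coins in Theorem~\ref{th:pcp} cannot be made to occur boundedly often unless PSPACE $=$ PH. Theorem~\ref{th:ssat} also conflicts with a published statement. Papadimitriou et al.~\cite[\S2 and \S3.1]{PPSW} state that Max-SSAT remains PSPACE-hard to approximate with bounded occurrences. As they note, this property is not in the statement of the theorem of~\cite{CFLS}; they derive it from its proof. By Theorem~\ref{th:ssat}, their statement implies PSPACE $=$ PH. We do not use it. Theorem~\ref{th:ssat} does not rule out hardness of their weighted online problem, where weights can grow with the number of occurrences.

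\subsection{Related Work.}

The greedy algorithm earns half of the optimum on unweighted instances~\cite{Ada}. For weighted instances, the guarantees of~\cite{BGLMNR} were improved in~\cite{AGM,BGMMS,PRSW} to $0.395\,\opt$ on general graphs, and by Derakhshan et al.~\cite{DGM} to $0.58\,\opt$ on bipartite graphs.

Chen et al.~\cite{CIKMR} proved NP-hardness when probes are made in a limited number of rounds. Dean et al.~\cite{DGV} proved that exact optimization is PSPACE-hard for general stochastic packing. Papadimitriou et al.~\cite{PPSW} studied hardness for online matching with a fixed arrival order. From their reduction we borrow the representation of true literals by unmatched vertices, tested by edges that rarely appear. Teng and Yang~\cite{TY} recently proved APX-hardness for i.i.d.\ arrivals, and pointed out that the earlier reductions depend on a fixed order.

The fixed-order version of Theorem~\ref{th:pcp} is due to Condon et al.~\cite{CFLS}. The closest technique is that of Arnon, Chiesa and Yogev~\cite{ACY}, who run a protocol on all subsequences of a fixed sequence of rounds and merge the resulting claims. We use this idea on the paths of a depth-robust graph, where it yields soundness against every order of play. Such graphs go back to~\cite{Sch}. Ours is a multiscale graph of the kind used for maximum acyclic subgraph in~\cite{CMM}.

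Interactive proofs with little communication were studied in~\cite{GH,GVW}. Our pruning procedure depends instead on the ratio of the communication to the logarithm of the inverse error. It draws on the penalties for foresight used in information relaxation~\cite{BSS}, and on Marton's coupling argument~\cite{Mar}.

\subsection{Preliminaries.}

An edge may be probed once, and only while both endpoints are unmatched and have been probed fewer times than their timeouts. Weights are nonnegative. We sample the states of all edges in advance and hide them from the policy. Whether $e$ is probed does not depend on the state of $e$. Hence the expected reward of a policy is
\begin{equation}\label{eq:reward}
\sum_e w_e\,p_e\Pr[e\text{ is probed}].
\end{equation}
Some optimal policy is deterministic, and a recursion of depth $|E|$ computes $\opt$ in polynomial space.

We use Pinsker's inequality: distributions at total variation distance $d$ have KL divergence at least $2d^2$, in nats and hence also in bits. We also use the following four known results.

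\begin{fact}[Arithmetization~\cite{Sha,She}]\label{f:arith}
Let $\Psi$ be a closed quantified 3-CNF formula with $s$ variables, and let $\F$ be a finite field. There are $L,D\ge2$, polynomial in $|\Psi|$ and independent of $\F$, and polynomials $P_0,\dots,P_L$ on $\F^s$ of total degree at most $D$, such that:
\begin{enumerate}
\item $P_0$ is the constant $1$ if $\Psi$ is true, and the constant $0$ otherwise.
\item $P_L$ can be evaluated in polynomial time.
\item For $j<L$ we have $P_j(z)=f_j\bigl(z,P_{j+1}(z^{j,0}),P_{j+1}(z^{j,1})\bigr)$. Here $f_j$ is computable in polynomial time, and $z^{j,b}$ is $z$ with one coordinate, determined by $j$, set to $b$.
\end{enumerate}
\end{fact}

(The polynomial $P_L$ arithmetizes the clauses, and each $f_j$ applies one quantifier or linearizes one variable.)

\begin{fact}[Assignment testers~\cite{BGHSV,DR,Din}]\label{f:pcpp}
For every $\rho>0$ there are $\kappa>0$ and a polynomial-time algorithm that turns a Boolean circuit $C(y)$ into a 3-CNF formula $\psi(y,\pi)$ with the following properties. If $C$ accepts $y$, then some $\pi$ satisfies all clauses. If no accepted input is within relative Hamming distance $\rho$ of $y$, then every $\pi$ violates at least a $\kappa$ fraction of the clauses.
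\end{fact}

\begin{fact}[Codes~\cite{Jus}]\label{f:code}
There is a constant $\delta_0>0$ such that, for every message length, a binary linear code of relative distance at least $\delta_0$ can be constructed in polynomial time.
\end{fact}

\begin{fact}[Approximate counting~\cite{Sto}]\label{f:count}
Let $A$ be a set of strings of a given length. For a prefix $h$, let $N(h)$ count the strings in $A$ that extend $h$. A deterministic machine with a $\Sigma_2^{A}$ oracle computes a number $\widetilde N(h)$ with $N(h)\le\widetilde N(h)\le(1+1/T)N(h)$, in time polynomial in the length and $T$.
\end{fact}

\section{Stochastic Matching}\label{sec:match}

In this section we derive Theorems~\ref{th:main} and~\ref{th:policy} from Theorem~\ref{th:pcp}.

\subsection{The Construction}

Let $\varphi$ be a box formula with $m$ clauses and a nonempty set $X$ of choice variables. Delete repeated literals within each clause, and let $d_z$ be the number of occurrences of variable $z$. Then $\sum_z d_z\le3m$. Fix a constant $\eta\le\eps_0/18$ with $1/\eta$ an integer, and put
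\[
W=2/\eta^3,\qquad \theta=\frac{\eta}{(6W+7)|X|}.
\]
Each variable $z$ has a \emph{hub} $h_z$ and two \emph{literal vertices} $[z=0]$ and $[z=1]$. These have unlimited timeouts. Each choice variable $x$ has a vertex $g_x$, and each clause $C$ has a vertex $u_C$. These have timeout $1$. The edges are as follows, where $x$ is a choice variable and $r$ is a coin.

\begin{center}
\begin{tabular}{llcc}
edge & endpoints & probability & weight\\ \hline
choice & $(h_x,[x=b])$ for $b=0,1$ & $1-\eta$ & $2Wd_x$\\
backup & $(h_x,g_x)$ & $1$ & $Wd_x$\\
guard & $(g_x,h_r)$, for $r$ the coin in the box of $x$ & $\theta$ & $2d_x/\theta$\\
toss & $(h_r,[r=0])$ & $1/2$ & $2Wd_r$\\
fallback & $(h_r,[r=1])$ & $1$ & $Wd_r$\\
test & $(u_C,[z=b])$ for each literal ``$z=b$'' of $C$ & $\eta/d_z$ & $d_z/\eta$
\end{tabular}
\end{center}

The graph is bipartite, with the hubs and clause vertices on one side. We identify the coin $r$ with the state of its toss edge, so $r=1$ means that this edge exists. In the intended play, each hub is matched to its false literal, which leaves the true literal available for tests. Each probe of a test edge earns $1$ in expectation.

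The vertex $g_x$ enforces the timing rule. Its single probe should be saved for the backup edge until $x$ has been chosen. After that it should be spent on the guard edge, before the toss can remove $h_r$.

Define
\[
V_x=Wd_x(2-\eta^2),\qquad K=\sum_{x}(V_x+2d_x)+\sum_r\tfrac32Wd_r .
\]
Note that $K+m\le(6W+7)m$.

\subsection{Completeness}

\begin{lem}\label{lem:complete}
If $\val(\varphi)=1$, then $\opt\ge K+m-6\eta m$.
\end{lem}

\begin{proof}
Take a deterministic strategy that always satisfies $\varphi$, and run the following policy. It halts if a guard edge ever succeeds.
\begin{quote}
1. When the strategy opens a box with coin $r$, do:\\
\hspace*{1em} a. For each $x$ in the box, with chosen value $b$, probe the edges from $h_x$ to $[x=1-b]$, $[x=b]$ and $g_x$ in this order, until one succeeds. If $g_x$ is unused, probe its guard edge.\\
\hspace*{1em} b. Probe the toss edge, and then the fallback edge if the toss fails. Report $r$ to the strategy.\\
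2. For each clause $C$, take its first true literal. If that literal vertex is unmatched, probe the test edge from $u_C$ to it.
\end{quote}
Let $\mathcal N$ be the event that no guard edge exists. By~\eqref{eq:reward}, the expected reward is at least
\[
(1-\theta|X|)\sum_e w_ep_e\Pr[e\text{ is probed}\mid\mathcal N].
\]
In this sum, the three edges at $h_x$ contribute $V_x$, and the guard edge of $x$ contributes $2d_x(1-\eta^2)$. The toss and fallback edges of $r$ contribute $\frac32Wd_r$.

The literal selected for $C$ depends only on the coins. Its vertex is unmatched at $C$'s turn unless the first probe at its choice hub failed, or another test edge at that vertex exists. Each event has probability at most $\eta$, so $C$ contributes at least $1-2\eta$.

The sum is therefore at least $K-6\eta^2m+(1-2\eta)m\ge K+m-5\eta m$. Finally, $\theta|X|(K+m)\le\eta m$.
\end{proof}

\subsection{Soundness}

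\begin{lem}\label{lem:sound}
$\opt\le K+m\cdot\val(\varphi)+3\eta m$.
\end{lem}

\begin{proof}
Fix a deterministic policy. A choice variable $x$ becomes \emph{settled} at the first moment when one of the following happens:
\begin{enumerate}
\item[(i)] the policy is about to probe a choice edge of $x$;
\item[(ii)] the policy is about to probe an edge at $g_x$;
\item[(iii)] a test edge at a literal vertex of $x$ has just succeeded;
\item[(iv)] the policy halts.
\end{enumerate}
We call $x$ \emph{clean} in case~(i), and write $\mathcal D_x$ for the event that it is not clean. Let $\mathcal L_x$ be the event that $x$ is \emph{late}, meaning that the toss edge of its box is probed while $x$ is unsettled. For a coin $r$, let $\mathcal F_r$ be the event that $h_r$ does not end up matched to the vertex of its false literal.

The policy defines a strategy for the box formula. The player simulates the policy, using private randomness for all edges except the toss edges. When the policy is about to probe a toss edge, she opens that box. She sets $x=b$ if $x$ has already been settled by a probe of $(h_x,[x=1-b])$, and sets $x=0$ if it has not been settled by a choice edge. She then reports the coin as the outcome of the probe. When the policy halts, she opens the remaining boxes by the same rule. This gives an assignment that satisfies at most $m\cdot\val(\varphi)$ clauses in expectation.

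Call a test probe a \emph{cheat} if its literal is false under this assignment. Each $u_C$ is probed at most once. So the expected reward from test edges is at most $m\cdot\val(\varphi)$ plus the expected number of cheats. We show that the losses on the other edges pay for the cheats.

\begin{cl}\label{cl:loss}
The expected reward is at most
\begin{enumerate}
\item[(a)] $V_x-W\eta^2d_x\Pr[\mathcal D_x]$ from the three edges at $h_x$;
\item[(b)] $2d_x-d_x\Pr[\mathcal L_x]$ from the guard edge of $x$;
\item[(c)] $\frac32Wd_r-Wd_r\Pr[\mathcal F_r]$ from the toss and fallback edges of $r$.
\end{enumerate}
\end{cl}

\begin{proof}
For (a), put $w=Wd_x$ and condition on the history when $x$ is settled. No edge at $h_x$ has been probed yet. The reward is at most the weight of the best edge at $h_x$ that exists and is still usable. In case~(i) this has expectation $w(2-\eta^2)=V_x$. In case~(ii), either the backup is taken, for reward $w$, or it becomes unusable, and the expectation is $2w(1-\eta^2)$. In case~(iii) one choice edge is unusable, and the expectation is $w(2-\eta)$. In case~(iv) the reward is $0$. Since $\eta\le1/2$, each of the last four values is at most $V_x-w\eta^2$.

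For (b), suppose that $x$ is late. The toss succeeds with conditional probability $1/2$. In that case $h_r$ is matched before any probe at $g_x$, so the guard edge is never probed. Now apply~\eqref{eq:reward}.

For (c), the reward is $Wd_r(1+r)$ if $h_r$ is matched to its false literal. Otherwise it is at least $Wd_r$ smaller.
\end{proof}

\begin{cl}\label{cl:cheat}
The expected number of cheats is at most $(d_r/\eta)\Pr[\mathcal F_r]$ at a coin $r$, and at most
\[
d_x\bigl((1+1/\eta)\Pr[\mathcal D_x]+\Pr[\mathcal L_x]+\eta\bigr)
\]
at a choice variable $x$.
\end{cl}

\begin{proof}
For a test edge $e$ at a coin $r$, the event that $e$ is probed as a cheat depends only on the states of other edges. So the expected number of successful cheats at $r$ is $\eta/d_r$ times the expected number of cheats. At most one cheat at $r$ succeeds, and a success implies $\mathcal F_r$. This gives the first bound.

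Next consider the test probes at $x$ made while $x$ is unsettled. Each succeeds with probability $\eta/d_x$. At most one succeeds, and a success implies $\mathcal D_x$. So their expected number is at most $(d_x/\eta)\Pr[\mathcal D_x]$.

There are at most $d_x$ later test probes at $x$. None is a cheat if $x$ is clean, is not late, and the probe that settles it succeeds, because the false literal is then matched. The probability that $x$ is clean and this probe fails is at most $\eta$. A union bound gives the claim.
\end{proof}

Add the bounds in the two claims. The terms in $\Pr[\mathcal L_x]$ cancel. The terms in $\Pr[\mathcal D_x]$ and $\Pr[\mathcal F_r]$ have nonpositive coefficients, since $W\eta^2\ge1+1/\eta$ and $W\ge1/\eta$. What remains is at most $K+m\cdot\val(\varphi)+\eta\sum_xd_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $Z=K+m-6\eta m$. If $\val(\varphi)=1$, then $\opt\ge Z$. If $\val(\varphi)\le1-\eps_0$, then
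\[
\opt\le Z-(\eps_0-9\eta)m\le Z-\eps_0m/2.
\]
Since $Z\le(6W+7)m$, we may take $\eps=\eps_0/(12W+14)$. Membership in PSPACE was noted in the preliminaries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:policy}]
Consider the instances above. Merlin sends a circuit, and Arthur simulates its policy, treating an illegal probe as a halt. Rewards are polynomially bounded and $Z\ge1/2$. So polynomially many simulations distinguish expected reward at least $(1-\eps/2)Z$ from expected reward at most $(1-\eps)Z$. This puts PSPACE in MA. With oracle gates, it puts PSPACE in MA relative to that oracle, and hence in PH.
\end{proof}

\section{Stochastic Satisfiability with Free Order}\label{sec:pcp}

We now prove Theorem~\ref{th:pcp} by reduction from the truth of a quantified formula $\Psi$. Let $L$ and $D$ be as in Fact~\ref{f:arith}.

\subsection{A Graph with Robust Long Paths}

Put $k=\lceil32\ln L\rceil$ and $N=2^k$, so $N$ is polynomial in $L$. Define a directed multigraph $\Gamma$ with node set $\{0,1\}^k$. For every $j\in\{1,\dots,k\}$ and every pair $y,y'\in\{0,1\}^k$, it has an arc from $(y_{<j},0,y_{>j})$ to $(y_{<j},1,y'_{>j})$. All arcs go forward in lexicographic order.

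\begin{lem}\label{lem:dag}
Any set containing more than $3/4$ of the arcs of $\Gamma$ contains a directed path with $L$ arcs.
\end{lem}

\begin{proof}
Suppose a set of arcs has no such path. Label each node $v$ by the length $\lambda(v)\in\{0,\dots,L-1\}$ of the longest path in the set that ends at $v$. Every arc $(u,v)$ in the set has $\lambda(u)<\lambda(v)$.

For a prefix $w$ of length $j-1$, let $\mu_{w,b}$ be the law of the label of a uniform node with prefix $wb$. Let $d_w$ be the total variation distance between $\mu_{w,0}$ and $\mu_{w,1}$. For a uniform node $Y$, the chain rule gives
\[
\ln L\ \ge\ I(\lambda(Y);Y)\ =\ \sum_{j=1}^k I(\lambda(Y);Y_j\mid Y_{<j})\ \ge\ \sum_{j=1}^k\E\bigl[d_{Y_{<j}}^2/2\bigr].
\]
The last step is Pinsker's inequality, since each $\mu_{w,b}$ is at distance $d_w/2$ from their average. So for uniform $j$ and $w$ we have $\E[d_w^2]\le1/16$, and hence $\E[d_w]\le1/4$.

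Given $j$ and $w$, the tail and head of a uniform arc have independent labels with laws $\mu_{w,0}$ and $\mu_{w,1}$. If the laws were equal, the label would increase with probability at most $1/2$. So it increases with probability at most $1/2+d_w$. Averaging shows that the set contains at most $3/4$ of the arcs.
\end{proof}

\subsection{A Protocol on All Paths}

Put $\Delta=2N$, and let $\ell$ be the least even integer with $\mathrm e^{\ell/16}\ge8(L+1)D\Delta$. Let $\F$ be the field with $2^\ell$ elements, identified with $\{0,1\}^\ell$. Its size is polynomial and exceeds $D\Delta$. Fix $2N$ distinct elements $\alpha_{u,b}\in\F$, indexed by nodes $u$ and bits $b$.

A \emph{message} $M$ consists of a pair $(\gamma_j,Q_j)$ for each \emph{level} $j=0,\dots,L$. Here $\gamma_j:\F\to\F^s$ is a curve whose coordinates have degree at most $\Delta$, and $Q_j$ is a univariate polynomial of degree at most $D\Delta$. We write $M$ as the bit string of its coefficients. Level $j$ is \emph{true} if $Q_j=P_j\circ\gamma_j$, and \emph{false} otherwise. Define
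\[
\Bad(M)=\{r\in\F:\ Q_j(r)=P_j(\gamma_j(r))\text{ for some false level }j\}.
\]
Distinct polynomials of degree at most $D\Delta$ agree in at most $D\Delta$ points, so $|\Bad(M)|\le(L+1)D\Delta$.

Each node will send a message and then receive a challenge from $\F$. The test for an arc $(u,v)$ reads the message $M=(\gamma_j,Q_j)_j$ and challenge $r$ of $u$, and the message $M'=(\gamma'_j,Q'_j)_j$ of $v$.
\begin{quote}
The test $T_u(M,r,M')$ accepts if all of the following hold.\\
1. $Q_0$ is the constant $1$.\\
2. For each $j<L$, with $z=\gamma_j(r)$:\\
\hspace*{1em} a. $\gamma'_{j+1}(\alpha_{u,b})=z^{j,b}$ for $b=0,1$;\\
\hspace*{1em} b. $Q_j(r)=f_j\bigl(z,Q'_{j+1}(\alpha_{u,0}),Q'_{j+1}(\alpha_{u,1})\bigr)$.\\
3. Level $L$ of $M'$ is true.
\end{quote}
The test runs in polynomial time, since condition~3 can be checked at every point of $\F$.

\begin{lem}\label{lem:honest}
If $\Psi$ is true, then each node $v$ can choose a message $M_v$, depending only on the challenges $r_u$ of earlier nodes, so that $T_u(M_u,r_u,M_v)$ accepts for every arc $(u,v)$.
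\end{lem}

\begin{proof}
Take $\gamma_0=0$. For each $j<L$, condition 2a for the earlier nodes prescribes the curve at level $j+1$ of $M_v$ at fewer than $2N$ distinct points. Choose this curve by interpolation. Then choose the polynomials so that every level is true. Conditions 1 and 2b follow from Fact~\ref{f:arith}.
\end{proof}

\begin{lem}\label{lem:path}
Suppose $\Psi$ is false, and fix any messages $M_v$. Call an arc $(u,v)$ \emph{good} if $T_u(M_u,r,M_v)$ accepts for some $r\notin\Bad(M_u)$. Then at most $3/4$ of the arcs are good.
\end{lem}

\begin{proof}
Otherwise Lemma~\ref{lem:dag} gives a path $v_0,\dots,v_L$ of good arcs. We show by induction that level $j$ of $M_{v_j}$ is false. For $j=0$ this follows from condition~1, since $P_0=0$.

Suppose level $j$ of $M_{v_j}$ is false but level $j+1$ of $M_{v_{j+1}}$ is true. Let $r$ witness that the arc between them is good. Condition~2 and Fact~\ref{f:arith} give $Q_j(r)=P_j(\gamma_j(r))$. So $r\in\Bad(M_{v_j})$, a contradiction.

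Hence level $L$ of $M_{v_L}$ is false, which contradicts condition~3 for the last arc.
\end{proof}

Lemma~\ref{lem:path} makes no reference to time. We only need each node to fix its message while much of its own challenge is still unknown.

\subsection{From the Protocol to Boxes}

Let $\Enc$ be the code of Fact~\ref{f:code} for messages, with block length $n_0$. Put $\rho=\delta_0/8\le1/8$. Each node $v$ gets $\ell$ boxes, each with $n_0$ choice variables. Let $y_v\in\{0,1\}^{\ell n_0}$ list the choice variables of these boxes, and let $r_v\in\F$ list their coins. Each box is meant to hold a full copy of $\Enc(M_v)$. For $r\in\F$, let $\bar r$ be $r$ with every bit repeated $n_0$ times.

For each arc $e=(u,v)$, build a polynomial-size circuit that accepts exactly the strings
\[
\bigl(\Enc(M)^\ell,\ \bar r,\ \Enc(M')^\ell\bigr)\quad\text{such that }T_u(M,r,M')\text{ accepts}.
\]
The exponent $\ell$ denotes repetition. Codewords can be recognized and decoded by linear algebra. Apply Fact~\ref{f:pcpp} with proximity $\rho/3$, and substitute $(y_u,\bar r_u,y_v)$ for the input. This gives a formula $\psi_e$ with its own auxiliary variables $\pi_e$.

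Put all the $\pi_e$ into one further box, whose coin occurs in no clause. Repeat each $\psi_e$ a whole number of times so that the clause counts agree within a factor of $2$. The box formula $\varphi$ is the conjunction of these formulas.

\begin{proof}[Proof of Theorem~\ref{th:pcp}]
Suppose $\Psi$ is true. The player visits the nodes in lexicographic order and writes $\Enc(M_v)$ into each box of $v$, with $M_v$ from Lemma~\ref{lem:honest}. She opens the further box last and fills in the $\pi_e$. All clauses are satisfied.

Suppose $\Psi$ is false, and fix any strategy. For each node $v$, consider the moment when $\ell/2$ of its boxes have been opened. Let $M_v$ be a message whose codeword, repeated $\ell/2$ times, is closest to the contents of those boxes. Call $v$ \emph{lucky} if $r_v$ is within Hamming distance $\ell/8$ of an element of $\Bad(M_v)$.

At that moment $M_v$ is determined, while the other $\ell/2$ coins of $v$ are uniform and independent of the history. Hoeffding's inequality and a union bound give
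\[
\Pr[v\text{ is lucky}]\ \le\ (L+1)D\Delta\cdot\mathrm e^{-\ell/16}\ \le\ 1/8.
\]

Call an arc $(u,v)$ \emph{close} if, at the end of play, $(y_u,\bar r_u,y_v)$ is within relative distance $\rho/3$ of an accepted string $(\Enc(M)^\ell,\bar r,\Enc(M')^\ell)$. The three parts have equal length, so each is within relative distance $\rho$ of its counterpart.

On the first $\ell/2$ boxes opened at $u$, the word $y_u$ is then within relative distance $2\rho=\delta_0/4$ of the repeated codeword of $M$. Every other repeated codeword is at relative distance at least $3\delta_0/4$ there. Hence $M=M_u$, and likewise $M'=M_v$. Also, $r$ is within Hamming distance $\ell/8$ of $r_u$. So a close arc whose tail is not lucky is good.

By Lemma~\ref{lem:path}, in every play at least $1/4$ of the arcs either are not close or have a lucky tail. In expectation, at most $1/8$ of the arcs have a lucky tail. So in expectation at least $1/8$ of the arcs are not close. For each such arc, a $\kappa$ fraction of $\psi_e$ is violated. Allowing for the factor $2$ between clause counts, we get $\val(\varphi)\le1-\kappa/16$.
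\end{proof}

\section{Approximation with Few Alternations}\label{sec:upper}

\subsection{Pruning a Game against Nature}

Consider a game with $T$ steps. In step $i$ the player names an action $a_i\in\{0,1\}^b$. Nature replies with a bit $o_i$ drawn from $P(\cdot\mid h_i)$, where $h_i=(a_1,o_1,\dots,a_i)$ and $P$ is computable in polynomial time. A \emph{transcript} is a string $\tau=(a_1,o_1,\dots,a_T,o_T)$. We write $P(\tau)=\prod_iP(o_i\mid h_i)$.

For a distribution $\mu$ on transcripts, let $\mu(\cdot\mid h_i)$ be the conditional law of the next reply. Define
\[
\bias(\mu)=\E_{\tau\sim\mu}\sum_{i=1}^T\bigl|\mu(1\mid h_i)-P(1\mid h_i)\bigr|.
\]
A distribution with small bias is close to one that a strategy can produce. The next lemma searches for such a distribution by repeatedly discarding transcripts in which nature's replies are too predictable.

\begin{lem}\label{lem:prune}
Let $A$ be a set of transcripts decidable in polynomial time, let $1\le s\le T$ be an integer, and put $J=\lceil(b+1)T/s\rceil$. There is an alternating machine that runs in polynomial time with $O(J)$ alternations, such that:
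\begin{enumerate}
\item[(a)] If some strategy produces a transcript in $A$ with probability more than $J2^{-s}$, the machine accepts.
\item[(b)] If the machine accepts, there is a distribution $\mu$ on $\{\tau\in A:P(\tau)>0\}$ with $\bias(\mu)\le\sqrt{T(s+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The machine evaluates the following definition.
\begin{quote}
1. Put $A_0=A$.\\
2. For $t=0,\dots,J-1$, do:\\
\hspace*{1em} a. Let $\widetilde N_t$ be the estimates of Fact~\ref{f:count} for $A_t$. Put
\[
q_t(o\mid h)=\frac{\widetilde N_t(ho)}{\widetilde N_t(h0)+\widetilde N_t(h1)},
\]
\hspace*{1em} or $1/2$ if the denominator is zero. Put $q_t(\tau)=\prod_iq_t(o_i\mid h_i)$.\\
\hspace*{1em} b. Put $A_{t+1}=\{\tau\in A_t:\ q_t(\tau)\le2^sP(\tau)\}$.\\
3. Accept if $A_J$ is nonempty.
\end{quote}

Membership in $A_{t+1}$ is decided by one fixed polynomial-time procedure with a $\Sigma_2^{A_t}$ oracle. An alternating machine simulates this procedure by guessing the oracle answers and universally choosing one to verify. It treats the resulting queries to $A_t$ in the same way. Each computation path then ends with at most one query to $A_t$ or its complement. So each level adds $O(1)$ alternations and a fixed polynomial amount of time.

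For (a), fix a strategy, which we may take to be deterministic. The numbers $q_t(\tau)$ sum to $1$ over the transcripts consistent with it. Hence $\E[q_t(\tau)/P(\tau)]\le1$. By Markov's inequality, step $t$ discards the transcript of the strategy with probability at most $2^{-s}$. So that transcript lies in $A_J$ with positive probability.

For (b), we have $|A_0|\le2^{(b+1)T}\le2^{sJ}$ and $|A_J|\ge1$. So $|A_t|\le2^s|A_{t+1}|$ for some $t<J$. Let $U$ be uniform on $A_t$ and let $\mu$ be uniform on $A_{t+1}$. Every $\tau\in A_{t+1}$ has $q_t(\tau)>0$, and so $P(\tau)>0$.

The divergence $\mathrm{KL}(\mu\|U)$ is at most $s$ bits. The chain rule splits it into nonnegative terms for the actions and the replies. Keeping only the replies gives
\[
\E_\mu\sum_i\log_2\frac{\mu(o_i\mid h_i)}{U(o_i\mid h_i)}\le s.
\]
For $\tau\in A_{t+1}$ we also have
\[
\prod_iU(o_i\mid h_i)\le(1+1/T)^Tq_t(\tau)\le2^{s+2}P(\tau).
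\]
Combining the two inequalities,
\[
\E_\mu\sum_i\mathrm{KL}\bigl(\mu(\cdot\mid h_i)\,\|\,P(\cdot\mid h_i)\bigr)\le2s+2.
\]
By Pinsker's inequality, $\E_\mu\sum_i|\mu(1\mid h_i)-P(1\mid h_i)|^2\le s+1$. The Cauchy--Schwarz inequality now bounds the bias.
\end{proof}

A player can use $\mu$ by keeping a \emph{shadow} transcript. She draws each action from $\mu$, conditioned on the shadow so far. She then observes a bit with law $P(\cdot\mid h_i)$, where $h_i$ is the shadow history. She extends the shadow by a reply with law $\mu(\cdot\mid h_i)$, maximally coupled to that bit. The completed shadow has law $\mu$. The expected number of \emph{disagreements} between observed bits and shadow replies is $\bias(\mu)$.

\begin{proof}[Proof of Theorem~\ref{th:ssat}]
Delete the pairs $(x_i,r_i)$ in which neither variable occurs, and pad so that $T=3m$. Here $b=1$ and all replies are fair coins. Let $A$ be the set of assignments that satisfy at least $Z$ clauses. Take $s=\lceil\delta T\rceil$ for a small constant $\delta$. Then $J\le\lceil2/\delta\rceil$ is a constant. We may assume that $m$ is large and $Z\ge0$.

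If the optimum is at least $Z+\eps m$, an optimal strategy lands in $A$ with probability at least $\eps>J2^{-s}$. So the machine accepts.

Conversely, suppose the machine accepts. The player follows a shadow of $\mu$. Each disagreement costs at most $k$ clauses. So the optimum is at least
\[
Z-k\sqrt{T(s+1)}\ \ge\ Z-3km\sqrt{3\delta}.
\]
This exceeds $Z-\eps m$ when $\delta$ is small enough.
\end{proof}

\subsection{Stochastic Matching: Bounded Weights}

Fix $0<\eps\le1/2$, and assume that every $p_e\ge p$. Discard vertices with timeout $0$. We use the following observation several times.

\begin{quote}
$(*)$ The expected reward that a policy collects from a set $E'$ of edges is at most the optimum of the instance restricted to $E'$.
\end{quote}
Indeed, a policy for $E'$ can simulate the other edges with private randomness. In particular, $\opt$ is additive over disjoint unions, and edges of weight zero can be deleted.

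\begin{lem}\label{lem:bounded}
Suppose all weights lie in $[1,H]$, and put $B=H/(\eps p)$. Then $\opt$ can be estimated within a factor $1\pm3\eps$ from $O(B)$ runs of an alternating machine. Each run uses $B^{O(1)}\log n$ alternations and time polynomial in the input size and $B$.
\end{lem}

\begin{proof}
Assume that there is at least one edge. Put $\delta=(\eps^2p^3/(7H^2))^2$, and replace the instance by $\lceil n/\delta^2\rceil$ disjoint copies. Let $\nu$ be the size of a maximum matching in the new graph. Then $\opt\ge p\nu$, and every reward is at most $H\nu$.

Consider the game with $T=\lceil H\nu/(\eps p^2)\rceil$ steps in which an action names an edge. If that edge may be probed, the reply is the outcome of the probe. Any other action is a pass, with reply $0$. We have $b=O(\log(n/\delta))$. Take $s=\lceil\delta T\rceil\ge n/\delta$. Then $J=O(\delta^{-1}\log(n/\delta))$ and $J2^{-s}<\eps p/H$. For a threshold $Z\ge0$, apply Lemma~\ref{lem:prune} to the set $A$ of transcripts with reward at least $Z$.

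Suppose $\opt\ge Z+2\eps p\nu$. Each probe succeeds with probability at least $p$, so an optimal policy makes at most $\nu/p$ probes in expectation. By Markov's inequality, stopping it after $T$ probes loses at most $H\nu\cdot\nu/(pT)\le\eps p\nu$. The stopped policy has expected reward at least $Z+\eps p\nu$. It therefore reaches $A$ with probability at least $\eps p/H$, and the machine accepts.

Conversely, suppose the machine accepts. We follow a shadow of $\mu$, which is a legal run with reward at least $Z$. After a disagreement, we mark both endpoints of the edge. When the shadow probes an edge with no marked endpoint, we really probe it. Otherwise we draw the observed bit privately.

At an unmarked vertex, the real probes are a subset of the shadow's probes and have the same outcomes. So every real probe is legal. We obtain every edge of the shadow matching whose endpoints are never marked. Each disagreement thus costs at most $2H$, and
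\[
\opt\ \ge\ Z-2H\sqrt{T(s+1)}\ \ge\ Z-2HT\sqrt{3\delta}\ \ge\ Z-\eps p\nu.
\]

Run the machine for every multiple $Z$ of $\eps p\nu$ in $[0,H\nu]$. The largest accepted threshold is within $3\eps p\nu\le3\eps\,\opt$ of $\opt$.
\end{proof}

\subsection{Stochastic Matching: Arbitrary Weights}

We separate the weight scales by the standard shifting argument. Put $Q=\lceil1/(\eps p)\rceil\ge2$ and $k=\lceil1/\eps\rceil$. The \emph{class} of an edge is $\lfloor\log_Qw_e\rfloor$. For $\sigma\in\{0,\dots,k-1\}$, delete the classes congruent to $\sigma$ modulo $k$. The deleted classes split the remaining edges into nonempty groups $G_1,G_2,\dots$, listed from heaviest to lightest. Weights within a group differ by a factor of at most $Q^k$. Weights in different groups differ by a factor of at least $Q$. Put $S_\sigma=\sum_j\opt(G_j)$.

\begin{lem}\label{lem:shift}
$(1-4\eps)\max_\sigma S_\sigma\le\opt\le\max_\sigma S_\sigma/(1-\eps)$.
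\end{lem}

\begin{proof}
For some $\sigma$, an optimal policy collects at most $\eps\,\opt$ from the deleted edges. The upper bound then follows from $(*)$.

For the lower bound, run optimal policies for $G_1,G_2,\dots$ in turn. If an edge has an endpoint that was touched by the policy of an earlier group, simulate its probe privately. All real probes are then legal.

Let $\omega_j$ be the least weight in $G_j$. At a vertex touched by the policy of $G_j$, the later groups lose at most $\omega_j(Q^{-1}+Q^{-2}+\cdots)\le2\omega_j/Q$. So each probe of that policy causes a loss of at most $4\omega_j/Q$. It contributes at least $p\omega_j$ to $\opt(G_j)$ in expectation. The total expected loss is therefore at most $4S_\sigma/(pQ)\le4\eps S_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
For every $\sigma$, rescale each group and apply Lemma~\ref{lem:bounded} with $H=Q^k$. By Lemma~\ref{lem:shift}, the results determine $\opt$ within a factor $1\pm O(\eps)$. One alternating machine can guess the results of all these runs and universally choose one to verify. For fixed $\eps$, the quantity $B$ is polynomial in $1/p$. Replacing $\eps$ by a small constant multiple of itself gives the theorem.
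\end{proof}

\section{Final Remarks}

The constant in Theorem~\ref{th:main} is very small, and a wide gap remains between it and the known approximation ratios. Our reduction uses weights, timeouts and small probabilities together. We do not know whether approximation stays PSPACE-hard for unweighted instances with arbitrary probabilities, or for instances without timeouts. Theorem~\ref{th:upper} is a bound on complexity and does not give an efficient algorithm. Its factor $\log n$ is the cost of naming the next edge to probe. It is open whether this factor can be removed, which would place the case of constant probabilities in the polynomial hierarchy.

\begin{thebibliography}{99}\small
\bibitem{Ada} M. Adamczyk. Improved analysis of the greedy algorithm for stochastic matching. \emph{Inf. Process. Lett.}, 2011.
\bibitem{AGM} M. Adamczyk, F. Grandoni, J. Mukherjee. Improved approximation algorithms for stochastic matching. \emph{ESA}, 2015.
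\bibitem{ACY} G. Arnon, A. Chiesa, E. Yogev. Hardness of approximation for stochastic problems via interactive oracle proofs. \emph{CCC}, 2022.
\bibitem{BGLMNR} N. Bansal, A. Gupta, J. Li, J. Mestre, V. Nagarajan, A. Rudra. When LP is the cure for your matching woes: improved bounds for stochastic matchings. arXiv:1008.5356, 2010.
\bibitem{BGHSV} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 2006.
\bibitem{BSS} D. Brown, J. Smith, P. Sun. Information relaxations and duality in stochastic dynamic programs. \emph{Oper. Res.}, 2010.
\bibitem{BGMMS} B. Brubach, N. Grammel, W. Ma, C. MacRury, A. Srinivasan. Improved guarantees for offline stochastic matching via new ordered contention resolution schemes. arXiv:2106.06892.
\bibitem{CMM} M. Charikar, K. Makarychev, Y. Makarychev. On the advantage over random for maximum acyclic subgraph. \emph{FOCS}, 2007.
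\bibitem{CIKMR} N. Chen, N. Immorlica, A. Karlin, M. Mahdian, A. Rudra. Approximating matches made in heaven. \emph{ICALP}, 2009.
\bibitem{CFLS} A. Condon, J. Feigenbaum, C. Lund, P. Shor. Random debaters and the hardness of approximating stochastic functions. \emph{SIAM J. Comput.}, 1997.
\bibitem{DGV} B. Dean, M. Goemans, J. Vondr\'ak. Adaptivity and approximation for stochastic packing problems. \emph{SODA}, 2005.
\bibitem{DGM} M. Derakhshan, A. Ghasemi, C. MacRury. Approximation algorithms for action-reward query-commit matching. arXiv:2603.13487, 2026.
\bibitem{Din} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.
\bibitem{DR} I. Dinur, O. Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 2006.
\bibitem{GH} O. Goldreich, J. H{\aa}stad. On the complexity of interactive proofs with bounded communication. \emph{Inf. Process. Lett.}, 1998.
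\bibitem{GVW} O. Goldreich, S. Vadhan, A. Wigderson. On interactive proofs with a laconic prover. \emph{Comput. Complexity}, 2002.
\bibitem{GN} A. Gupta, V. Nagarajan. A stochastic probing problem with applications. \emph{IPCO}, 2013.
\bibitem{Jus} J. Justesen. A class of constructive asymptotically good algebraic codes. \emph{IEEE Trans. Inf. Theory}, 1972.
\bibitem{Mar} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inf. Theory}, 1986.
\bibitem{PPSW} C. Papadimitriou, T. Pollner, A. Saberi, D. Wajc. Online stochastic max-weight bipartite matching: beyond prophet inequalities. \emph{EC}, 2021. Section numbers refer to arXiv:2102.10261.
\bibitem{PRSW} T. Pollner, M. Roghani, A. Saberi, D. Wajc. Improved online contention resolution for matchings and applications to the gig economy. \emph{EC}, 2022.
\bibitem{Sch} G. Schnitger. On depth-reduction and grates. \emph{FOCS}, 1983.
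\bibitem{Sha} A. Shamir. IP $=$ PSPACE. \emph{J. ACM}, 1992.
\bibitem{She} A. Shen. IP $=$ PSPACE: simplified proof. \emph{J. ACM}, 1992.
\bibitem{Sto} L. Stockmeyer. On approximation algorithms for \#P. \emph{SIAM J. Comput.}, 1985.
\bibitem{TY} Y. Teng, Z. Yang. Computational hardness of online stochastic matching. arXiv:2611.23157, 2026.
\end{thebibliography}

\end{document}
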